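\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\df}{\overset{def}{=}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}.}

\begin{document}

\title[Instability of the vacuum above the Cherenkov threshold]{Instability of the vacuum for the Vlasov--Maxwell system above the Cherenkov threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider the three-dimensional Vlasov--Maxwell system for particles which can outrun electromagnetic waves: Newtonian particles, or relativistic particles in a medium of refractive index $n>1$. We prove that the vacuum is nonlinearly unstable, in contrast with the theorem of Glassey and Strauss for $n=1$. For every $N$, data supported in a fixed ball and arbitrarily small in $C^N$ can reach size $\exp(c(\log T)^{3/2})$ in $C^1\times C^2$ before time $T$. If $N$ is large, the $H^N$ norm of the electromagnetic field alone can reach this size.
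\end{abstract}

\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

\subsection{The set up}

Two species of particles, with charges $\pm1$ and densities $f_\pm(t,x,p)\geq0$, where $x,p\in\R^3$, interact with a field $F=(E,B)$ according to
\begin{equation}\label{VM}
\left\{\begin{array}{l}
\partial_tf_\pm+v\cdot\nabla_xf_\pm\pm(E+v\times B)\cdot\nabla_pf_\pm=0,\\[2pt]
\partial_tE-\curl B=-j,\qquad \dive E=\rho,\\[2pt]
\partial_tB+\curl E=0,\qquad\ \ \dive B=0,
\end{array}\right.
\qquad (\rho,j)\df\int(1,v)(f_+-f_-)\,dp.
\end{equation}
Waves travel at speed one, and the velocity of a particle is
$$
v=v(p)\df\frac{p}{\sqrt{1+|p|^2/n^2}},\qquad 1\leq n\leq\infty .
$$
For $n=1$ this is the relativistic Vlasov--Maxwell system. For $n=\infty$ it is the classical, or Newtonian, one. For $1<n<\infty$ it describes relativistic particles in a non-dispersive dielectric of index $n$.

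For $V<n$, let $\mathcal D_V$ be the set of smooth initial data which satisfy the two divergence equations, vanish for $|x|\geq1$, and have $f_\pm=0$ for $|v|\geq V$. When $n=1$, small data in $\mathcal D_V$ give global solutions for which $\nabla_xf_\pm$ stays bounded, and the field and its derivatives decay. The proofs use in an essential way that $|v|<1$.

This leads to the following question: {\bf does the vacuum remain stable if some particles move as fast as the waves, or faster?} We show that it does not, for any $n>1$ and any $V>1$.

\subsection{Wave-particle resonances}

This subsection is heuristic, and is not used in the proofs.

\subsubsection{The resonant sets}
A particle of velocity $v$ sees a wave of frequency $\xi$ oscillate at the rate $\xi\cdot v-|\xi|$. In the language of \cite{GMS}, the time and space resonant sets are
$$
\mathcal T=\{\xi\cdot v=|\xi|\},\qquad \mathcal S=\{v=\xi/|\xi|\}\subset\mathcal T .
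$$
Neither meets $\{|v|<1\}$. The first is the Cherenkov cone. The second consists of the particles which travel with the wave. The Lorentz force of a plane wave vanishes on $\mathcal S$, so that one might expect this null structure to preserve stability.

\subsubsection{The mechanism}
The instability combines the two resonances. Let $q=|x|-t$ and $s=\log t$. A cloud of superluminal particles, of size $\kappa$, radiates through $\mathcal T$ at all time scales. Near the light cone this produces a radial electric field of order $\kappa s/t^2$, and a tangential force of order $\kappa/t^2$. A particle which stays on the cone thus acquires an angular momentum of order $\kappa s$.

Now add an outgoing pulse of the form $\epsilon b(q)/|x|$. Its radial force is proportional to the angular momentum, and the motion is approximately
\begin{equation}\label{model}
\frac{d^2q}{ds^2}-\frac{dq}{ds}=\epsilon\kappa s\,\big(b(q)+\beta\big),
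\end{equation}
where the constant $\beta$ comes from the radial Cherenkov field. At a saddle of \eqref{model}, phase space is stretched at a rate of order $\sqrt{\epsilon\kappa s}$. The total stretching is of order $\exp(c\,s^{3/2})$, which exceeds every power of $t$, however small $\epsilon$ and $\kappa$ are.

\subsection{Previous results}

Local smooth solutions were constructed by Wollman \cite{Wo}, Asano \cite{As} and Degond \cite{De}, and global weak solutions by DiPerna and Lions \cite{DL}. For $n=1$, the inequality $|v|<1$ lets the field gain a derivative. This is the basis of the continuation criterion of Glassey and Strauss \cite{GS1}, and was interpreted as a non-resonance condition by Bouchut, Golse and Pallard \cite{BGP}.

Stability of the vacuum for $n=1$ is due to Glassey and Strauss \cite{GS2}, for compactly supported data small in $C^1\times C^2$. The support assumptions were relaxed, and the asymptotics described, by Schaeffer \cite{Sc}, Bigorgne \cite{Bi1,Bi2}, Wang \cite{Wa}, Wei and Yang \cite{WY}, and Pankavich and Ben-Artzi \cite{PB}. In particular, by \cite[Theorem 1.1]{PB}, data in $\mathcal D_V$ which are small in $C^2\times C^3$ give global solutions with
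\begin{equation}\label{GSbound}
\|\nabla_xf_\pm(t)\|_{L^\infty}\leq C,\qquad \|\nabla_x^2F(t)\|_{L^\infty}\leq C\,\frac{\log(2+t)}{1+t}.
\end{equation}
Global regularity for large data, with $n=1$ and one species, was recently announced in \cite{OA}.

For $n=\infty$, the small data theory has been carried over under hypotheses which keep all particles below the speed of light; see \cite[Theorem 4]{GS2} and \cite{PB}. We know of no published result deciding whether this restriction is needed for stability. Finite-time blow-up for the Newtonian system is the subject of the very recent preprint \cite{BU}. Its full text was not available to us, and we use nothing from it.

The acceleration of a trapped particle along a wave front is familiar in plasma physics as the surfatron effect \cite{KD}. Here it is driven by the plasma's own Cherenkov field. The proof also uses the variables $(x/t,x-tv)$, as in Flynn, Ouyang, Pausader and Widmayer \cite{FOPW}, the peeling of free Maxwell fields \cite{CK}, and Wa\.zewski's shooting method \cite{Wz}.

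\subsection{Main results and organisation of the paper}

\subsubsection{Instability of the vacuum}

\begin{theorem}\label{main}
There is a universal constant $N_0$ with the following property. Let $1<V<n\leq\infty$ and let $N\geq2$ be an integer. There is $c>0$ such that, for every sufficiently small $\epsilon>0$ and every $T\geq T_0(\epsilon)$:
\begin{itemize}
\item[(i)] There are data in $\mathcal D_V$, of $C^N$ norm at most $\epsilon$, and a time $t\leq T$, such that the solution of \eqref{VM} is smooth on $[0,t]$ and
$$
\|\nabla_xf_+(t)\|_{L^\infty}+\|\nabla_x^2F(t)\|_{L^\infty}\geq\exp\big(c\,\epsilon^2(\log T)^{3/2}\big).
$$
\item[(ii)] If $N\geq N_0$, there are data in $\mathcal D_V$, of $C^N$ norm at most $\epsilon$, and a time $t\leq T$, such that the solution is smooth on $[0,t]$ and
$$
\|F(t)\|_{H^N}\geq\exp\big(c\,\epsilon^2(\log T)^{3/2}\big).
$$
\end{itemize}
\end{theorem}

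\begin{remark}
\begin{itemize}
\item By (i), the bounds \eqref{GSbound} do not hold uniformly on any neighborhood of the vacuum, even if their right-hand sides are replaced by $C(1+t)^M$. This is so whatever number of derivatives is assumed small. Since the support is fixed, weights in $x$ or $p$ do not help either.
\item By (ii), the instability is not confined to the distribution function. It survives averaging in velocity.
\item The data depend on $T$, as usual for instability in the sense of Lyapunov. We do not decide whether small solutions can blow up in finite time, and we do not claim that $\|F(t)\|_{L^\infty}$ fails to decay.
\end{itemize}
\end{remark}

\subsubsection{The field of a superluminal cloud}
In Section~\ref{sec:field} we construct a small global solution whose particles are all superluminal, and compute its field near the light cone (Theorem~\ref{thm:field}).

\subsubsection{Trajectories near the light cone}
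Section~\ref{sec:traj} justifies \eqref{model} and the resulting stretching (Theorem~\ref{thm:traj}). The logarithm in the radial field is used there to find a trajectory along which the compression takes place in physical space.

\subsubsection{The nonlinear problem}
In Section~\ref{sec:nl} we put a small amount of matter on these trajectories and deduce Theorem~\ref{main}.

\subsection{Notations}\label{notations}
\begin{itemize}
\item We regard $f_\pm$ as functions of $v$. With $\Gamma(v)\df(1-|v|^2/n^2)^{-1/2}$, one has $dp=\Gamma^5dv$, and the characteristics are
$$
\dot x=v,\qquad \dot v=\pm M(v)F,\qquad M(v)F\df\Gamma^{-1}\big(I-n^{-2}v\otimes v\big)(E+v\times B).
$$
The value of $\Gamma$ for $|v|=1$ is denoted $\Gamma_1$.
\item We set $r=|x|$, $\omega=x/r$, $q=r-t$, $s=\log t$. The gradient on the unit sphere is $\nabla_\omega$. A vector splits as $E=E_r\omega+E_\perp$, and
$$
\alpha\df E_\perp+\omega\times B,\qquad\mbox{so that}\qquad tE+x\times B=tE_r\omega+t\alpha+q\,\omega\times B .
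$$
In the plane $\{x_3=0\}$, the polar angle is $\theta\in(-\pi,\pi]$, and $\alpha_\theta=E_\theta-B_3$.
\item \emph{Symmetric} means invariant under $x_3\mapsto-x_3$, with $v,E$ transforming as vectors and $B$ as a pseudovector. A symmetric field leaves the \emph{planar} phase space $\{x_3=v_3=0\}$ invariant.
\item Let $c_0\df\min(V-1,1)/8$ and $m\df N+10$. We choose a large initial time $t_0=e^{s_0}$, then $\epsilon$ small depending on $t_0$, and finally $T$ large depending on $\epsilon$. We set
$$
\delta\df t_0^{-1/2},\qquad\kappa\df\epsilon^3 .
$$
Constants in $\lesssim$ and $O(\cdot)$ depend only on $n,V,N$.
\item We use the standard local theory \cite{As,De,Wo}: smooth compactly supported data give a unique smooth solution, which continues as long as $\|F(t)\|_{C^1}$ is bounded. (Such a bound controls the momentum support and $\|\nabla f_\pm\|_{L^\infty}$, after which the $H^k$ energy estimates are linear.) The same holds in the presence of a smooth external field.
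\end{itemize}

\section{Asymptotic equivalent for the field of a superluminal cloud}\label{sec:field}

\subsection{Main result}

Let
$$
b(q)\df q-\tfrac32q^2,\qquad a(q)\df\int_0^qb=\tfrac12(q^2-q^3).
$$
The notation $O_1(\cdot)$ means that the bound holds for a function and for its first derivatives in $q$ and $\theta$.

\begin{theorem}\label{thm:field}
There is a smooth symmetric solution $(f^0_\pm,F^0)$ of \eqref{VM} on $[t_0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] At time $t_0$ it is supported in $\{r\leq2t_0,\ |v|\leq V\}$ and has $C^N$ norm at most $C(t_0)\epsilon$. For all $t$, $\|F^0(t)\|_{H^{m-1}}\leq C(t_0)\epsilon$, and $f^0_\pm=0$ for $r\leq(1+4c_0)t$.
\item[(ii)] For $t/2\leq r\leq(1+2c_0)t$, the field $F=F^0$ satisfies
\begin{equation}\label{rough}
|F|\lesssim\frac\epsilon t,\qquad|tE+x\times B|\lesssim\frac{\epsilon\log t}{t}.
\end{equation}
\item[(iii)] For $x_3=0$ and $|q|\leq2$, it satisfies $|\partial_3F|\lesssim t^{-2}$ and
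\begin{align}
rB_3&=\epsilon b(q)+O_1(\delta\epsilon),\label{asB}\\
tr\alpha_\theta&=\kappa\cos\theta+O_1(\delta\kappa+\epsilon/t),\label{asa}\\
t^2E_r&=2\kappa s\sin\theta+\mathcal E,\label{asE}
\end{align}
where $|\mathcal E|\lesssim\kappa+\delta\kappa s|\theta|$, $\ |\partial_q\mathcal E|\lesssim\kappa$ and $|\partial_\theta\mathcal E|\lesssim\kappa+\delta\kappa s$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:field}}

Recall the tangential components of Maxwell's equations:
\begin{equation}\label{tang}
\begin{split}
\partial_t(rE_\perp)&=\partial_r(r\,\omega\times B)-\omega\times\nabla_\omega B_r-rj_\perp,\\
\partial_t(r\,\omega\times B)&=\partial_r(rE_\perp)-\nabla_\omega E_r .
\end{split}
\end{equation}

\step{Step 1: an explicit Cherenkov field}
Fix $h\geq0$ in $C_c^\infty((1+5c_0,1+6c_0))$, normalized so that
$$
Q(\zeta)\df-\int_\zeta^\infty\zeta_1^2h(\zeta_1)\,d\zeta_1\qquad\mbox{satisfies}\qquad\int_1^\infty\frac{Q(\zeta)}{\zeta^3}\,d\zeta=-2 .
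$$
Consider the expanding dipole $(\rho_*,j_*)\df t^{-3}h(r/t)\,\omega_2\,(1,x/t)$. We look for its field in the form
\begin{equation}\label{dipole}
E_*=\frac{\Psi+Q(r/t)}{r^2}\,\omega_2\,\omega+\frac{\partial_r\Psi}{2r}\,(e_2)_\perp,\qquad B_*=-\frac{\partial_t\Psi}{2r}\,\omega\times e_2,
\end{equation}
with $\Psi=\Psi(t,r)$. Since $\nabla_\omega\omega_2=(e_2)_\perp$ and $\Delta_\omega\omega_2=-2\omega_2$, all of Maxwell's equations hold identically except the second line of \eqref{tang}. That line becomes
$$
\partial_t^2\Psi-\partial_r^2\Psi+\frac{2(\Psi+Q)}{r^2}=0 .
$$
For a function of $\zeta=r/t>1$, it reads $((\zeta^2-1)\Psi')'+2\zeta^{-2}(\Psi+Q)=0$. Take the solution which vanishes for $\zeta\geq1+6c_0$. On $(1,1+5c_0]$, where $Q$ is constant,
\begin{equation}\label{selfsim}
\Psi+Q=C_1\Big(\frac1\zeta\log\frac{\zeta-1}{\zeta+1}+2\Big)+\frac{C_2}\zeta .
\end{equation}
The function $(\zeta^2-1)(\Psi'/\zeta+\Psi/\zeta^2)$ has derivative $-2Q/\zeta^3$, vanishes for large $\zeta$, and tends to $2C_1$ as $\zeta\to1$. Hence $C_1=-2$.

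To continue this solution across the light cone, fix a smooth function $\Phi$ equal to $-2q\log|q|$ for $q\leq-1$ and to $-2q\log q+C_2q$ for $q\geq1$. The function $\Pi\df r^{-1}(\Phi(r-t)-\Phi(-r-t))$ is a smooth radial solution of the wave equation. For $r\leq(1+5c_0)t$, redefine $\Psi$ by
\begin{equation}\label{psi}
\Psi+Q=r\partial_r\Pi=\Phi'(q)-\frac{\Phi(q)}r+\frac{2t}r\log(r+t)-2 .
\end{equation}
This agrees with \eqref{selfsim} when $q\geq1$. In this region, \eqref{dipole} is the free field
$$
E_*=-\tfrac12\curl\curl(\Pi e_2),\qquad B_*=-\tfrac12\partial_t\curl(\Pi e_2).
$$
We have thus obtained a smooth solution $F_*$ of Maxwell's equations on $[t_0,\infty)\times\R^3$, with source $(\rho_*,j_*)$, supported in $r\leq(1+6c_0)t$.

By \eqref{dipole} and \eqref{psi}, for $r\leq(1+5c_0)t$,
$$
r\alpha_*=\tfrac12(\partial_t+\partial_r)\Psi\,(e_2)_\perp=\Big(\frac{\Phi(q)}{2r^2}+\frac{q\log(r+t)}{r^2}+\frac{2t}{r(r+t)}\Big)(e_2)_\perp .
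$$
In the region of (ii) we have $\Psi=O(\log t)$, and $\partial_r\Psi$, $-\partial_t\Psi$ both equal $\Phi''(q)+O(t^{-1}\log t)$, with $|\Phi''|\lesssim(1+|q|)^{-1}$. Therefore $\kappa F_*$ satisfies \eqref{rough}. In the region of (iii), $|\nabla_\omega F_*|\lesssim t^{-1}$ and
\begin{equation}\label{star}
rB_{*3}=O_1(1),\qquad tr\alpha_{*\theta}=\cos\theta+O_1(\delta),\qquad t^2E_{*r}=2s\sin\theta+O_1(1).
\end{equation}

\step{Step 2: a self-consistent cloud}
Fix a smooth radial $\varphi\geq0$, supported in the unit ball, with integral one. At time $t_0$, prescribe
\begin{equation}\label{clouddata}
f_\pm=\kappa\,\Gamma(v)^{-5}\varphi(x-t_0v)\,h(r/t_0)\,\frac{1\pm\omega_2}2,\qquad F=\kappa F_*(t_0).
\end{equation}
Then $\rho=\kappa\rho_*(t_0)$, so the divergence equations hold. The following is proved in Subsection~\ref{sub:cloud}.

\begin{proposition}\label{cloud}
The solution $(f^0_\pm,F^c)$ with data \eqref{clouddata} is global. It vanishes for $r\geq(1+7c_0)t$, and $f^0_\pm$ vanishes for $r\leq(1+4c_0)t$. Moreover $(\rho^\sharp,j^\sharp)\df(\rho,j)-\kappa(\rho_*,j_*)$ satisfies
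\begin{equation}\label{sharp}
\big\|t^3(\rho^\sharp,j^\sharp)(t,t\,\cdot)\big\|_{H^{m-1}}\lesssim\delta\kappa\qquad\mbox{for }t\geq t_0 .
\end{equation}
\end{proposition}

In particular $\|j(t)\|_{H^{m-1}}\lesssim\kappa t^{-3/2}$, so that $\|F^c(t)\|_{H^{m-1}}\leq C(t_0)\kappa$. By uniqueness the solution is symmetric. It is also invariant under the reflection $x_2\mapsto-x_2$ combined with $(f_\pm,F)\mapsto(f_\mp,-F)$. Hence $E^c_r$, like $E_{*r}$, vanishes on $\{x_2=0\}$.

\step{Step 3: the remainder}
Let $F^\sharp\df F^c-\kappa F_*$. We decompose it into fields to which the next lemma applies.

\begin{lemma}\label{peel}
Let $F$ solve Maxwell's equations without source for $t\geq2$, with $F(2)$ supported in $r\leq4$ and $\|F(2)\|_{H^8}\leq1$. Then $F=0$ for $|q|\geq6$, and for $t/2\leq r\leq2t$,
$$
|F|\lesssim t^{-1},\qquad|E_r|\lesssim t^{-2},\qquad|\alpha|\lesssim t^{-3}.
$$
The same bounds hold after applying $\partial_r$ or $\nabla_\omega$.
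\end{lemma}

The total charge of $\rho^\sharp$ is zero. Bogovski\u{\i}'s operator \cite{Bo} is a right inverse of the divergence on smooth mean zero functions compactly supported in a ball. It preserves compact support in the ball and is bounded in every $H^k$. Applied to $t^3\rho^\sharp(t,t\,\cdot)$, it gives $D$ supported in $r\leq2t$ with
$$
\dive D=\rho^\sharp,\qquad\|t^2D(t,t\,\cdot)\|_{H^{m-1}}\lesssim\delta\kappa .
$$
Let $R_k\df2^kt_0$, and let $\chi_k(t)=\chi(t/R_k)$, $k\geq0$, be a partition of unity on $[t_0,\infty)$ with $\chi$ supported in $[1/2,2]$. The sources
$$
(\rho_k,j_k)\df(\chi_k\rho^\sharp,\ \chi_kj^\sharp-\dot\chi_kD)
$$
satisfy the continuity equation, have $\rho_k(t_0)=0$, and add up to $(\rho^\sharp,j^\sharp)$. Thus $F^\sharp=\sum F_k$, where $F_k$ has source $(\rho_k,j_k)$ and zero data.

By the energy estimate, $R_k^2F_k(R_kt,R_kx)$ is $O(\delta\kappa)$ in $H^{m-1}$. It vanishes for $t\leq1/2$, is supported in $r\leq2t$, and is free for $t\geq2$. We use Sobolev's inequality for $t\leq2$ and Lemma~\ref{peel} for $t\geq2$. This shows that $F_k$ vanishes unless $|q|/6\leq R_k\leq2t$, and that for $t/2\leq r\leq2t$,
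$$
|F_k|\lesssim\frac{\delta\kappa}{R_kt},\qquad|E_{k,r}|\lesssim\frac{\delta\kappa}{t^2},\qquad|\alpha_k|\lesssim\frac{\delta\kappa R_k}{t^3}.
$$
These bounds also hold after applying $R_k\partial_r$ or $\nabla_\omega$. Summing over $k$,
\begin{equation}\label{rem}
|F^\sharp|\lesssim\frac{\delta\kappa}{(1+|q|)t},\qquad|E^\sharp_r|\lesssim\frac{\delta\kappa s}{t^2},\qquad|\alpha^\sharp|\lesssim\frac{\delta\kappa}{t^2},
\end{equation}
and likewise after applying $\partial_r$ or $\nabla_\omega$. The logarithm is absent from the bound for $\partial_rE_r^\sharp$. Since $E_r^\sharp=0$ for $\theta=0$, we also have $t^2|E_r^\sharp|\lesssim\delta\kappa s|\theta|$ on $\{x_3=0\}$.

\step{Step 4: adding a pulse}
Fix $\Phi_0\in C_c^\infty((-3,3))$ with $\Phi_0''=b$ on $[-2,2]$, and let
$$
\Pi_0\df\frac{\Phi_0(q)}r,\qquad E^w\df\partial_t\curl(\Pi_0e_3),\qquad B^w\df-\curl\curl(\Pi_0e_3).
$$
This is a symmetric free field, supported in $|q|\leq3$, with $|F^w|+|\nabla_\omega F^w|\lesssim t^{-1}$. A computation gives
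$$
E^w_r=0,\qquad\alpha^w=\frac{\Phi_0}{r^3}\,\omega\times e_3,\qquad rB^w_3\big|_{x_3=0}=\Phi_0''-\frac{\Phi_0'}r+\frac{\Phi_0}{r^2}.
$$
Its support does not meet that of $f^0_\pm$. Therefore $f^0_\pm$ and
$$
F^0\df\kappa F_*+F^\sharp+\epsilon F^w
$$
solve \eqref{VM}. The theorem follows by adding these formulas to \eqref{star} and \eqref{rem}. For the bound on $\partial_3F^0$, note that $\partial_3=r^{-1}e_3\cdot\nabla_\omega$ on $\{x_3=0\}$. \qed

\subsection{Proof of Proposition \ref{cloud}}\label{sub:cloud}

\step{Step 1: self-similar variables}
Let $z=x/t$ and $y=x-tv$, so that $v=z-e^{-s}y$. Write
$$
f_\pm=g_\pm(s,z,y),\qquad F=t^{-2}\mathcal F(s,z),\qquad(\rho,j)=t^{-3}\mathcal J(s,z).
$$
Then
\begin{equation}\label{geq}
\partial_sg_\pm-e^{-s}y\cdot\nabla_zg_\pm\mp M(v)\mathcal F\cdot\nabla_yg_\pm=0,\qquad\mathcal J=\int(1,v)\Gamma^5(g_+-g_-)\,dy .
\end{equation}
Let $\Omega\df\{1+3c_0<|z|<2\}$ and $\bar s\df s-s_0$. At $s=s_0$, the function $g=(g_+,g_-)$ and the restriction of $\mathcal F$ to $\Omega$ are $O(\kappa)$ in $C^m$. We work on an interval of existence on which
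\begin{equation}\label{boot}
\|\mathcal F(s)\|_{W^{1,\infty}(\Omega)}\leq\kappa^{1/2}.
\end{equation}

\step{Step 2: the support and the gradient}
Along a characteristic in the support of $g$, as long as $z\in\Omega$ and $|v|\leq V$, we have $|y|\leq1+\bar s$. Hence $|v-z|$ and the total variation of $z$ are $O(1/t_0)$. By continuity, $1+4c_0<|z|<1+7c_0$ and $|v|\leq V$ on the support of $g$. By finite speed of propagation, $\mathcal F=0$ for $|z|\geq1+7c_0$.

Let $Y_\pm(s,z)\df\mp\int_{s_0}^sM(z)\mathcal F(s',z)\,ds'$. Along a characteristic, the derivative of $y-Y_\pm(s,z)$ is $O(e^{-s}(1+\bar s)^2)$. Therefore
\begin{equation}\label{fiber}
|y-Y_\pm(s,z)|\leq2\qquad\mbox{on the support of }g_\pm .
\end{equation}
Next, differentiating \eqref{geq},
$$
\frac d{ds}\|\nabla_yg\|_{L^\infty}\lesssim e^{-s}\|\nabla_{z,y}g\|_{L^\infty},\qquad\frac d{ds}\|\nabla_zg\|_{L^\infty}\lesssim\kappa^{1/2}\|\nabla_yg\|_{L^\infty}.
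$$
This gives first $\|\nabla_{z,y}g\|_{L^\infty}\lesssim\kappa e^{\bar s/4}$, and then $\|\nabla_yg\|_{L^\infty}\lesssim\kappa$.

\step{Step 3: high derivatives}
Fix $t$, and apply the energy estimate for Maxwell's equations in the domain of dependence $\{(t',x):t_0\leq t'\leq t,\ r\geq t'+3c_0t\}$. The solution vanishes there unless $t'\geq3t/7$. Only times comparable to $t$ contribute, so that after rescaling
\begin{equation}\label{fieldest}
\|\mathcal F(s)\|_{H^k(\Omega)}\lesssim\kappa+\sup_{s'\leq s}\|\mathcal J(s')\|_{H^k},\qquad k\leq m .
\end{equation}
By \eqref{fiber} and the Cauchy--Schwarz inequality, $\|\mathcal J\|_{H^m}\lesssim\|g\|_{H^m}$.

Apply $k$ derivatives to \eqref{geq}, with $2\leq k\leq m$. The commutator with the force term is bounded by a sum of terms $|\nabla^i\mathcal F|\,|\nabla^{k-l}\nabla_yg|$, where $1\leq l\leq k$ and $i\leq l$. Let $\vartheta=(l-1)/(k-1)$. We use H\"older's inequality, then \eqref{fiber} to integrate the first factor in $y$, and then the Gagliardo--Nirenberg inequalities. The $L^2$ norm of such a term is thus
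\begin{align*}
&\lesssim\|\mathcal F\|_{W^{l,2/\vartheta}(\Omega)}\|\nabla^{k-l}\nabla_yg\|_{L^{2/(1-\vartheta)}}\\
&\lesssim\big(\|\mathcal F\|_{W^{1,\infty}(\Omega)}\|g\|_{H^k}\big)^{1-\vartheta}\big(\|\mathcal F\|_{H^k(\Omega)}\|\nabla_yg\|_{L^\infty}\big)^{\vartheta}.
\end{align*}
The cases $k\leq1$ are immediate, and the transport field in \eqref{geq} has divergence $O(e^{-s})$. We obtain
$$
\frac d{ds}\|g\|_{H^m}\lesssim(\kappa^{1/2}+e^{-s})\Big(\kappa+\sup_{s'\leq s}\|g(s')\|_{H^m}\Big),\qquad\mbox{hence}\qquad\|g(s)\|_{H^m}\lesssim\kappa e^{\bar s/4}.
$$

\step{Step 4: the current}
Write $\mathcal J=(\mathcal J^0,z\mathcal J^0-\mathcal I)$, where $\mathcal I\df e^{-s}\int y\,\Gamma^5(g_+-g_-)\,dy$. By Steps 2 and 3, $\|\mathcal I\|_{H^m}\lesssim\kappa t_0^{-1}e^{-\bar s/2}$. Conservation of charge reads $\partial_s\mathcal J^0=\dive_z\mathcal I$, and $\mathcal J^0(s_0)$ is the profile of $\kappa\rho_*$. Integrating in $s$ proves \eqref{sharp}.

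Now \eqref{fieldest} gives $\|\mathcal F\|_{H^{m-1}(\Omega)}\lesssim\kappa$, which improves \eqref{boot}. The bound on $j$ also controls $F$ in $H^{m-1}(\R^3)$. The solution is therefore global. \qed

\subsection{Proof of Lemma \ref{peel}}

This is classical (see \cite{CK}), and we recall the argument. The statement on the support is Huygens' principle. For the bounds we may assume that $t$ is large. Cartesian components of $F$ solve the wave equation, which commutes with translations and rotations. Kirchhoff's formula therefore gives $|F|\lesssim t^{-1}$, with up to three derivatives $\partial_r,\nabla_\omega$.

Integrating $\partial_r(r^2E_r)=-r\dive_\omega E_\perp$ from $q=6$ gives $|E_r|\lesssim t^{-2}$, with up to two derivatives. The same holds for $B_r$. Finally, \eqref{tang} implies
$$
(\partial_t-\partial_r)(r\alpha)=-\nabla_\omega E_r-\omega\times\nabla_\omega B_r .
$$
Integrating from $q=6$ along incoming rays gives the bounds on $\alpha$. \qed

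\section{Trajectories near the light cone}\label{sec:traj}

\subsection{Main result}

We must allow for a small perturbation of $F^0$. A smooth field $\widetilde F$ on $[t_0,T']\times\R^3$, with $T'\leq T$, is called \emph{admissible} if it is symmetric and
$$
\partial_t\widetilde B+\curl\widetilde E=0,\qquad\|\widetilde F(t)\|_{C^1}\leq T^{-4}.
$$
For $T$ large, $F\df F^0+\widetilde F$ then satisfies parts (ii) and (iii) of Theorem~\ref{thm:field} on $[t_0,T']$.

Consider a planar characteristic $Z=(x,v)$ of the positive species in the field $F$. Let $L\df\Gamma rv_\theta$ be its angular momentum. A prime on $q$, $L$ or $\theta$ denotes $d/ds$, so that $q'=t(v_r-1)$. Define
$$
\lambda(s)\df\Gamma_1^{-2}\sqrt{\epsilon\kappa s},\qquad\tau(s)\df\int_0^s\lambda,\qquad u\df\frac{q'}\lambda,\qquad\nu\df\frac L{\kappa s},\qquad\beta\df\frac{2\Gamma_1\theta}\epsilon .
$$
At each time, $(q,u,\nu,\beta)$ are coordinates on the part of the planar phase space where $x/t$ and $v$ are close to $e_1$. Let
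$$
s_1\df\epsilon^{-6},\qquad t_1\df e^{s_1},\qquad S\df\log T-1,\qquad\Lambda\df e^{\tau(S)}=\exp\big(\tfrac23\Gamma_1^{-2}\epsilon^2S^{3/2}\big).
$$
As $T\to\infty$, any power of $T$, and any constant depending on $\epsilon$, is $\Lambda^{o(1)}$.

Let $q_1\leq1/100$ be a small universal constant, fixed in Lemma~\ref{cone}, and $\beta_1\df q_1/4$. We use the rectangle of initial conditions at time $t_0$
$$
\mathcal P\df\big\{q=0,\ \ L=\epsilon,\ \ q'=\gamma\in[-1,1],\ \ \beta=\beta_0\in[-\beta_1,\beta_1]\big\}.
$$

\begin{theorem}\label{thm:traj}
Let $\widetilde F$ be admissible on $[t_0,T]$.
\begin{itemize}
\item[(i)] There is a characteristic $Z$, starting in $\mathcal P$, with the following property. Let $\phi(t,x,v)$ be smooth and constant along characteristics. Assume that its gradient in $(q,u,\nu,\beta)$ at $(t_1,Z(t_1))$ is within $1/10$ of $(1,-1,0,1)$. Then
$$
|\nabla_x\phi(e^S,Z(e^S))|\geq\Lambda^{2/5}.
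$$
\item[(ii)] Assume $\widetilde F=0$. There are a characteristic $Z$ starting at a point $Z_0\in\mathcal P$, a time $T_*\in[T/e,T]$ at which $|q|\leq2$, and a unit vector $\xi\in\R^3$, such that
\begin{equation}\label{squeeze}
\big|\nabla_{Z_0}\big(\xi\cdot x(T_*)\big)\big|\leq\Lambda^{-2/5}.
\end{equation}
The gradient is taken in all six initial variables. The linearized flow $U(t,t')$ along $Z$ satisfies $\|U(t,t')\|\leq\Lambda^K$ for $t,t'\in[t_0,T_*]$, with $K$ universal.
\end{itemize}
\end{theorem}

\subsection{Intermediate estimates}

The first lemma applies to both species, and also to non-planar characteristics.

\begin{lemma}\label{confine}
Let $\widetilde F$ be admissible on $[t_0,T']$, and $\mathcal W\df\{z\in\R^3:z_1\geq2/3,\ |z|\leq1+c_0\}$. If $x(t_0)/t_0$ and $v(t_0)$ belong to $\mathcal W$, then on $[t_0,T']$
$$
|v(t)-v(t_0)|\lesssim\epsilon,\qquad t/2\leq|x(t)|\leq(1+2c_0)t .
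$$
\end{lemma}

\begin{proof}
Let $y=x-tv$. As long as the second conclusion holds, \eqref{rough} gives
$$
t|\dot v|=|\dot y|\leq|tE+x\times B|+|y||B|\lesssim\frac\epsilon t(\log t+|y|).
$$
By Gronwall's inequality, $|y|\lesssim\sqrt{t_0t}$, and hence $\int|\dot v|\,dt\lesssim\epsilon$. Thus $x/t$ stays within $O(\epsilon)$ of the convex set $\mathcal W$, and we conclude by continuity.
\end{proof}

In particular, $x/t$ and $v$ equal $e_1+O(\delta)$ on the characteristics starting in $\mathcal P$. The planar equations of motion are
\begin{equation}\label{planar}
q''-q'=\mathcal G,\qquad L'=tr\alpha_\theta-q'\,rB_3,\qquad\theta'=\frac{tL}{\Gamma r^2},
\end{equation}
where $\mathcal G=t^2\ddot r$ is given by
\begin{equation}\label{force}
\mathcal G=\frac{t^2L^2}{\Gamma^2r^3}+\frac1\Gamma\Big(1-\frac{v_r^2}{n^2}\Big)t^2E_r+\frac{t^2L}{\Gamma^2r^2}\Big[\Big(1-\frac{v_r}{n^2}\Big)rB_3-\frac{v_r}{n^2}\,r\alpha_\theta\Big].
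\end{equation}

\begin{lemma}\label{slow}
Let $\bar L(s)\df\epsilon+\kappa s$. On a characteristic starting in $\mathcal P$, as long as $|q|\leq q_1$,
$$
\beta=\beta_0+O(\delta),\qquad L=\bar L-\epsilon a(q)+O(\delta\bar L),\qquad\mathcal G=\Gamma_1^{-4}\epsilon\big[Lb(q)+\kappa s\beta_0+O(\delta\bar L)\big].
$$
\end{lemma}

\begin{proof}
Assume provisionally that $|L|\leq2\bar L$. Both $\bar L/t$ and $\int_{s_0}^\infty\bar Le^{-s}\,ds$ are $O(\delta\epsilon)$. The equation for $\theta$ then gives the first statement, and in particular $|\theta|\lesssim\epsilon$.

To remove $q'$ from the equation for $L$, introduce $P\df L+\int_0^qrB_3\,d\tilde q$, the integral being taken at fixed $(t,\theta)$. Faraday's law reads
$$
(\partial_t+\partial_r)(rB_3)=\partial_\theta E_r-\partial_r(r\alpha_\theta).
$$
Together with \eqref{asB}--\eqref{asE}, it gives
$$
\frac{dP}{ds}=tr\alpha_\theta\big|_{q=0}+\int_0^q\big[t\partial_\theta E_r+\theta'\partial_\theta(rB_3)\big]\,d\tilde q=\kappa+O(\delta\kappa+\bar L/t).
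$$
Since $P(s_0)=\epsilon$ and $\kappa s_0\leq\delta\epsilon$, we get $P=\bar L+O(\delta\bar L)$. By \eqref{asB} this is the second statement, which improves the provisional bound.

For the third, insert \eqref{asB}--\eqref{asE} in \eqref{force}. Up to $O(\delta)$, the coefficients of $t^2E_r$ and of $L\,rB_3$ are $\Gamma_1^{-3}$ and $\Gamma_1^{-4}$. The first term of \eqref{force}, the term containing $\alpha_\theta$, and $\mathcal E$ are all $O(\delta\epsilon\bar L)$.
\end{proof}

Let $\mathcal Z$ be the set of points of $\mathcal P$ whose characteristic satisfies $|q|<q_1$ on $[s_0,S)$ and $q(S)=q_1$.

\begin{lemma}\label{shoot}
The set $\mathcal Z$ is the zero set of a continuous function $G$ on $\mathcal P$ such that $\pm G>0$ for $\gamma=\pm1$.
\end{lemma}

\begin{proof}
Suppose that $|q|$ first reaches $q_1$ at $s=s_e$, with $q(s_e)=\pm q_1$. By Lemma~\ref{slow} and $|\beta_0|\leq q_1/4$, we have $\pm\mathcal G>0$ there. If $q'(s_e)$ vanished, then $\pm q''(s_e)>0$, and $|q|$ would exceed $q_1$ just before $s_e$. The exit is therefore transverse.

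Define $G\df\pm(q_1+S-s_e)-q_1$ if such an exit occurs with $s_e\leq S$, and $G\df q(S)-q_1$ otherwise. By transversality $G$ is continuous, and its zero set is $\mathcal Z$. For $s\leq s_0+1$ one has $\mathcal G=O(\epsilon^2)$ before the exit. Thus, if $\gamma=\pm1$, then $\pm q'\geq1$ until the characteristic exits through $\pm q_1$, with $s_e\leq s_0+q_1$.
\end{proof}

For $s\geq s_1$ we use $\tau$ as the time variable. Let $\tau_1\df\tau(s_1)$ and $\tau_S\df\tau(S)$.

\begin{lemma}\label{limit}
For $s_1\leq s\leq\log T$, on the box $\mathcal K\df\{|q|,|u|,|\nu|,|\beta|\leq2\}$,
\begin{equation}\label{rescaled}
\frac d{d\tau}(q,u,\nu,\beta)=\big(u,\ \nu b(q)+\beta,\ 0,\ 0\big)+\mathcal R,\qquad\|\mathcal R(\tau,\cdot)\|_{C^1(\mathcal K)}\lesssim\delta .
\end{equation}
A characteristic starting in $\mathcal Z$ satisfies, on $[\tau_1,\tau_S]$,
$$
|q|\leq q_1,\qquad|u|\leq1,\qquad\nu=1+O(\delta),\qquad\beta=\beta_0+O(\delta).
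$$
\end{lemma}

\begin{proof}
By \eqref{planar}, $dq/d\tau=u$ and
$$
\frac{du}{d\tau}=\frac{\mathcal G}{\lambda^2}+\Big(1-\frac1{2s}\Big)\frac u\lambda,\qquad
\frac{d\nu}{d\tau}=\frac{tr\alpha_\theta-\kappa\nu}{\kappa s\lambda}-\frac{u\,rB_3}{\kappa s},\qquad
\frac{d\beta}{d\tau}=\frac{2\Gamma_1t\kappa s\,\nu}{\epsilon\lambda\Gamma r^2}.
$$
Since $s\geq\epsilon^{-6}$, we have $\lambda\gtrsim\epsilon^{-1}$ and $\epsilon/(\kappa s)\leq\epsilon^4$. Also $r/t-1$, $v_r-1$ and $v_\theta$ are $O(s/t)$ in $C^1(\mathcal K)$. By Theorem~\ref{thm:field},
$$
|\mathcal E|+|\partial_q\mathcal E|+|\partial_\beta\mathcal E|\lesssim\kappa+\delta\epsilon\kappa s\lesssim\delta\lambda^2\qquad\mbox{on }\mathcal K .
$$
Substituting \eqref{asB}--\eqref{asE} now gives \eqref{rescaled}.

The statements on $\nu$ and $\beta$ follow from Lemma~\ref{slow}. That lemma also gives $|du/d\tau|\leq2q_1+|u|/\lambda$. Since $|q|\leq q_1$, every unit interval in $[\tau_1,\tau_S]$ contains a point where $|u|\leq2q_1$. Hence $|u|\leq1$ throughout.
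\end{proof}

Let $\sigma=(\sigma_q,\sigma_u,\sigma_\nu,\sigma_\beta)$ be a covector transported by the flow, for instance the gradient of a function which is constant along characteristics. By \eqref{rescaled},
\begin{equation}\label{adjoint}
\frac{d\sigma}{d\tau}=-\big(\nu b'(q)\sigma_u,\ \sigma_q,\ b(q)\sigma_u,\ \sigma_u\big)+O(\delta|\sigma|).
\end{equation}
Set $\sigma_+\df\sigma_q-\sigma_u$ and $\sigma_0\df(\sigma_q+\sigma_u,\ \sigma_\nu,\ \sigma_\beta-\sigma_q)$.

\begin{lemma}\label{cone}
Along a characteristic starting in $\mathcal Z$, the cone $\{|\sigma_0|\leq\sigma_+/2\}$ is forward invariant on $[\tau_1,\tau_S]$. Inside it, $d\sigma_+/d\tau\geq\sigma_+/2$.
\end{lemma}

\begin{proof}
We have $|\nu b'(q)-1|+|b(q)|\leq5q_1+O(\delta)$. By \eqref{adjoint},
$$
\frac{d\sigma_+}{d\tau}=\sigma_+,\qquad\frac{d\sigma_0}{d\tau}=\big(-(\sigma_q+\sigma_u),0,0\big),
$$
up to errors at most $(Cq_1+O(\delta))|\sigma|$, with $C$ universal. In the cone, $|\sigma|$ is comparable to $\sigma_+$. Both claims follow if $q_1$, and then $\delta$, are small enough.
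\end{proof}

\subsection{Proof of Theorem \ref{thm:traj} (i)}

By Lemma~\ref{shoot}, $\mathcal Z$ is not empty. Take a characteristic starting there, and let $\sigma$ be the gradient of $\phi$ along it. At $\tau_1$, $\sigma$ lies in the cone and $\sigma_+\geq1$. By Lemma~\ref{cone},
\begin{equation}\label{growth}
\sigma_+(\tau_S)\geq e^{-\tau_1/2}\Lambda^{1/2}.
$$
The derivative $\omega\cdot\nabla_x$, at fixed $v$, equals $\partial_q+(\nu/r)\partial_\nu$. In the cone, $\sigma_q\geq\sigma_+/4$ and $|\sigma_\nu|\leq\sigma_+/2$. Therefore $|\nabla_x\phi|\geq\sigma_+(\tau_S)/8\geq\Lambda^{2/5}$ for $T$ large. \qed

\subsection{Proof of Theorem \ref{thm:traj} (ii)}

For $Z_0\in\mathcal Z$, let $\sigma$ be the transported covector with $\sigma(\tau_1)=(1,-1,0,1)$. Since $q$ and $\beta$ depend only on $(t,x)$, we look for $Z_0$ and a time at which $\sigma_u=\sigma_\nu=0$.

\step{Step 1: the limiting system}
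Consider \eqref{rescaled} with $\mathcal R=0$, $\nu$ close to $1$ and $|\beta|\leq\beta_1$. It has a saddle at $u=0$, $q=q_0(\nu,\beta)\in(-q_1,q_1)$, where $\nu b(q_0)+\beta=0$. The function
$$
I\df\tfrac12u^2-\nu\big(a(q)-a(q_0)\big)-\beta(q-q_0)
$$
is a first integral. Its gradient $\nabla I$ in the four variables therefore solves \eqref{adjoint} without error term, and it vanishes at the saddle.

For $\nu=1$, let $\bar Z_\beta(\tau)$ be the homoclinic orbit, with time normalized so that $q$ crosses $q_1$ upwards at $\tau=0$. For $\beta=0$ it is a translate of $q=\cosh^{-2}(\tau/2)$. It stays in the interior of $\mathcal K$. The velocity $u$ is positive until a turning time $\bar\tau(\beta)>0$. At that time $q=q_*$ is close to $1$, and $b(q_*)+\beta$ is close to $-1/2$.

Let $\bar\sigma_\beta\df-k_\beta\nabla I(\bar Z_\beta)$, normalized by $\bar\sigma_{\beta,+}(0)=1$. Then $k_\beta^{-1}=b(q_1)+\beta+u(0)>0$. We have $\bar\sigma_{\beta,u}=-k_\beta u$, which has a simple zero at $\bar\tau(\beta)$. Since $I=0$ on the orbit, at the turning time
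\begin{equation}\label{turn}
\bar\sigma_{\beta,q}=k_\beta\big(b(q_*)+\beta\big)\neq0,\qquad
\bar\sigma_{\beta,\nu}=k_\beta\big(a(q_*)-a(q_0)\big)=-k_\beta\,\beta\,(q_*-q_0).
\end{equation}
The last quantity changes sign with $\beta$. This is where the logarithmic term of \eqref{asE} is needed.

\step{Step 2: convergence to the limiting system}
Let $\Theta\df1+\max_{|\beta|\leq\beta_1}\bar\tau(\beta)$. Since $\lambda\gtrsim\epsilon^{-1}$, we have $\tau_S+\Theta\leq\tau(\log T)$. We claim that, in the coordinates $(q,u,\nu,\beta)$,
\begin{equation}\label{conv}
\sup_{Z_0\in\mathcal Z}\ \sup_{0\leq\tau\leq\Theta}\Big(\big|Z(\tau_S+\tau)-\bar Z_{\beta_0}(\tau)\big|+\Big|\frac{\sigma(\tau_S+\tau)}{\sigma_+(\tau_S)}-\bar\sigma_{\beta_0}(\tau)\Big|\Big)\longrightarrow0
\end{equation}
as $\delta\to0$ and $\tau_S-\tau_1\to\infty$.

Take any sequence of such parameters and of points of $\mathcal Z$, with $\beta_0\to\beta$, and shift time by $\tau_S$. By Lemmas~\ref{limit} and~\ref{cone}, a subsequence of the orbits and normalized covectors converges locally uniformly on $(-\infty,0]$. The limit solves \eqref{rescaled} and \eqref{adjoint} without error terms, and satisfies
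$$
\nu=1,\qquad|q|\leq q_1,\qquad q(0)=q_1,\qquad\sigma_+(0)=1,\qquad|\sigma(\tau)|\lesssim e^{\tau/2}.
$$
Since $b'\geq1/2$ on $[-q_1,q_1]$, the bounded function $w=(q-q_0)^2$ satisfies $d^2w/d\tau^2\geq w$. It therefore tends to zero at $-\infty$, and the limiting orbit is $\bar Z_\beta$.

Next, $d^2\sigma_u/d\tau^2=b'(q)\sigma_u$ with $b'(q)>0$. By the maximum principle, a solution which vanishes at $-\infty$ is determined by its value at $0$. The other components of $\sigma$ are obtained from $\sigma_u$ by integrating from $-\infty$. Thus the covectors vanishing at $-\infty$ form a line, and the limit is $\bar\sigma_\beta$. Convergence on $[0,\Theta]$ follows from continuous dependence. This proves \eqref{conv}.

\step{Step 3: a topological argument}
Choose $\delta$ so small, and $T$ so large, that the left-hand side of \eqref{conv} is below a small universal constant. Then, for each $Z_0\in\mathcal Z$, the function $\sigma_u$ has a first zero $\tau_*$ after $\tau_S$, close to $\tau_S+\bar\tau(\beta_0)$. By \eqref{adjoint} and \eqref{turn} this zero is simple, and
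\begin{equation}\label{big}
|\sigma_q(\tau_*)|\gtrsim\sigma_+(\tau_S).
\end{equation}
Hence $H\df\sigma_\nu(\tau_*)$ is continuous on the compact set $\mathcal Z$. By \eqref{turn}, $\mp H>0$ at the points of $\mathcal Z$ where $\beta_0=\pm\beta_1$.

By Tietze's theorem, extend $H$ to the two sides $\beta_0=\pm\beta_1$ of $\mathcal P$, keeping $\mp H\geq0$, and then to all of $\mathcal P$. By Lemma~\ref{shoot} and the Poincar\'e--Miranda theorem, $G$ and $H$ have a common zero $Z_0$. Then $Z_0\in\mathcal Z$ and $\sigma_u(\tau_*)=\sigma_\nu(\tau_*)=0$. Let $T_*$ be the time corresponding to $\tau_*$.

At time $T_*$ we have $\sigma=\Xi\cdot dx$, where $\Xi$ lies in the plane $\{x_3=0\}$ and $|\Xi|\geq|\sigma_q(\tau_*)|$. The planar gradient of $\Xi\cdot x(T_*)$ with respect to $Z_0$ is the covector $\sigma$ transported back to time $t_0$. It is bounded independently of $T$, because $t_1$ and $\sigma(\tau_1)$ are fixed. The derivatives in $x_3$ and $v_3$ vanish by symmetry. With $\xi\df\Xi/|\Xi|$, the bound \eqref{squeeze} follows from \eqref{big} and \eqref{growth}.

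\step{Step 4: the linearized flow}
By symmetry, $U$ splits into a planar and a normal block. On $[t_0,t_1]$ both are bounded independently of $T$. On $[t_1,T_*]$ the orbit stays in $\mathcal K$, where the vector field \eqref{rescaled} has a universal Lipschitz constant. The change of variables from $(q,u,\nu,\beta)$ to $(x,v)$, and its inverse, have derivatives bounded by a power of $T$. This bounds the planar block by a universal power of $\Lambda$.

On the plane, $E_3=B_1=B_2=0$ and $|\partial_3F|\lesssim t^{-2}$. The normal block is thus the flow of $\dot x_3=p_3/\Gamma$, $\dot p_3=O(t^{-2})x_3$. For this system $|x_3|+t|p_3|$ changes by at most a power of $T$. \qed

\section{Application to the nonlinear problem}\label{sec:nl}

We prove Theorem~\ref{main} for data given at time $t_0$, supported in $r\leq2t_0$, and of size $C(t_0)\epsilon$. This suffices, because $t_0$ is independent of $\epsilon$ and \eqref{VM} is invariant under
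$$
f_\pm\mapsto(2t_0)^2f_\pm(t_0+2t_0t,2t_0x,p),\qquad F\mapsto2t_0\,F(t_0+2t_0t,2t_0x).
$$
It is then enough to obtain lower bounds by fixed positive powers of $\Lambda$. Recall that $F^0$ is bounded in $H^N\cap C^2$, uniformly in time.

\subsection{Adding particles}

\begin{lemma}\label{add}
Let $\phi_\pm\geq0$ be smooth, symmetric, and supported in $\{x/t_0\in\mathcal W,\ v\in\mathcal W\}$, with $\int\phi_+dp=\int\phi_-dp$. Let $0<\eta\leq T^{-4}$. There is $T'\leq T$ such that the solution of \eqref{VM} with data $(f^0_\pm(t_0)+\phi_\pm,F^0(t_0))$ is smooth on $[t_0,T']$, and has the form $(f^0_\pm+\tilde f_\pm,F^0+\widetilde F)$, where:
\begin{itemize}
\item $\tilde f_\pm$ is constant along the characteristics of $F^0+\widetilde F$, and vanishes for $r\geq(1+2c_0)t$;
\item $\widetilde F$ is admissible, $\|\widetilde F(t)\|_{C^1}\leq\eta$, and $\|\widetilde F(t)\|_{L^2}\lesssim T^3\max_\pm\|\phi_\pm\|_{L^\infty}$;
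\item either $T'=T$, or $\|\widetilde F(T')\|_{C^1}=\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\tilde f_\pm,\widetilde F)$ solve the Vlasov--Maxwell system in the external field $F^0$, with data $(\phi_\pm,0)$. It is symmetric by uniqueness. Stop it at time $T$, or when $\|\widetilde F\|_{C^1}$ first reaches $\eta$. By the continuation criterion, it is smooth up to and including this time $T'$.

By Lemma~\ref{confine}, $\tilde f_\pm$ is supported in $\{r\leq(1+2c_0)t,\ |v|\leq V\}$. By finite speed of propagation, $\widetilde F$ also vanishes for $r\geq(1+2c_0)t$. It therefore exerts no force on $f^0_\pm$, and the sum solves \eqref{VM}. Finally, the current of $\tilde f_\pm$ is $O(\max\|\phi_\pm\|_{L^\infty})$ and is supported in $r\leq2t$. The energy estimate gives the $L^2$ bound.
\end{proof}

\subsection{Proof of Theorem \ref{main} (i)}

\step{Step 1: the data}
For planar initial conditions near $\mathcal P$, let $W$ be the value of $q-u+\beta$ at time $t_1$ under the flow of $F^0$. Choose a smooth symmetric $\phi^0_+\geq0$, supported in a small neighborhood of $\mathcal P$, whose restriction to the planar phase space equals $W$ plus a constant near $\mathcal P$. Let
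$$
\phi^0_-(x,v)\df\Gamma(v)^{-5}\,(2/c_0)^3\,\varphi\Big(\frac{v-\frac34e_1}{c_0/2}\Big)\int\phi^0_+\,dp .
$$
These functions do not depend on $T$. Apply Lemma~\ref{add} with
$$
\phi_\pm=\mu\phi^0_\pm,\qquad\mu\df\Lambda^{-1/5},\qquad\eta\df T^{-4}.
$$
For $T$ large, $\|\phi_\pm\|_{C^N}\leq\epsilon$.

\step{Step 2: the case $T'=T$}
As $T\to\infty$, the flow of $F^0+\widetilde F$ on the fixed interval $[t_0,t_1]$ converges in $C^1$ to that of $F^0$. Hence $\phi=\tilde f_+/\mu$ satisfies the assumption of Theorem~\ref{thm:traj}~(i). Since $f^0_+$ vanishes near the light cone,
$$
\|\nabla_xf_+(e^S)\|_{L^\infty}\geq\mu\Lambda^{2/5}=\Lambda^{1/5}.
$$

\step{Step 3: the case $\|\widetilde F(T')\|_{C^1}=\eta$}
At time $T'$, the Gagliardo--Nirenberg inequalities give
$$
T^{-4}\lesssim\|\widetilde F\|_{L^2}^{4/7}\|\nabla^2\widetilde F\|_{L^\infty}^{3/7}+\|\widetilde F\|_{L^2}^{2/7}\|\nabla^2\widetilde F\|_{L^\infty}^{5/7}.
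$$
Since $\|\widetilde F\|_{L^2}\leq\Lambda^{-1/5+o(1)}$, we get $\|\nabla^2\widetilde F(T')\|_{L^\infty}\geq\Lambda^{2/25-o(1)}$. The same bound follows for $F=F^0+\widetilde F$. This proves (i) in both cases. \qed

\subsection{Proof of Theorem \ref{main} (ii)}

\step{Step 1: the data}
Let $Z$, $Z_0=(x_0,v_+)$, $T_*$, $\xi$ and $K$ be given by Theorem~\ref{thm:traj}~(ii), and let $v_-\df\frac34e_1$. Apply Lemma~\ref{add} with
$$
\ell\df\Lambda^{-3K-1},\qquad\eta\df\ell^2,\qquad
\phi_\pm\df\ell^{N+1}\,\Gamma(v)^{-5}\,\varphi\Big(\frac{x-x_0}\ell\Big)\varphi\Big(\frac{v-v_\pm}\ell\Big).
$$
Then $\|\phi_\pm\|_{C^N}\lesssim\ell$, which is less than $\epsilon$ for $T$ large. Moreover $\iint\phi_+\,dx\,dp=\ell^{N+7}$ and $\|\widetilde F\|_{L^2}\leq\ell^N$.

\step{Step 2: the case $T'=T$}
Let $Z+\Delta$ be a characteristic of $F^0+\widetilde F$ starting in the support of $\phi_+$, so that $|\Delta(t_0)|\leq2\ell$. Since $F^0$ is bounded in $C^2$, Duhamel's formula gives, as long as $\Delta$ is small,
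$$
|\Delta(t)-U(t,t_0)\Delta(t_0)|\lesssim\Lambda^K\int_{t_0}^t\big(|\Delta|^2+\ell^2\big)\,dt' .
$$
If $|\Delta|\leq3\Lambda^K\ell$ up to time $t\leq T_*$, the right-hand side is $O(T\Lambda^{3K}\ell^2)=O(T\Lambda^{-1}\ell)$. By continuity, this bound on $\Delta$ holds on $[t_0,T_*]$. By \eqref{squeeze}, the spatial part $\Delta_x$ of $\Delta$ then satisfies
$$
|\Delta_x(T_*)|\leq1,\qquad|\xi\cdot\Delta_x(T_*)|\leq3\Lambda^{-2/5}\ell .
$$
Let $\rho_\pm\df\int\tilde f_\pm(T_*)\,dp$. We have shown that $\rho_+$ is supported in the intersection of a unit ball with a slab of width $6\Lambda^{-2/5}\ell$. The Cauchy--Schwarz inequality and $N-1$ applications of Poincar\'e's inequality give
$$
\ell^{N+7}=\int\rho_+\,dx\lesssim\|\rho_+\|_{L^2}\lesssim\big(\Lambda^{-2/5}\ell\big)^{N-1}\|\nabla^{N-1}\rho_+\|_{L^2}.
$$
The support of $\rho_+$ lies in $\{|q|\leq3\}$. By Lemma~\ref{confine}, that of $\rho_-$ lies in $\{r\leq0.9\,T_*\}$, so the two are disjoint. Since $\dive\widetilde E(T_*)=\rho_+-\rho_-$,
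$$
\|\widetilde F(T_*)\|_{H^N}\gtrsim\ell^8\Lambda^{2(N-1)/5}=\Lambda^{2(N-1)/5-8(3K+1)}.
$$
The exponent is at least $1$ for $N\geq N_0\df60K+24$.

\step{Step 3: the case $\|\widetilde F(T')\|_{C^1}=\eta$}
By Sobolev's inequality and interpolation,
$$
\ell^2\lesssim\|\widetilde F(T')\|_{H^3}\lesssim\ell^{N-3}\,\|\widetilde F(T')\|_{H^N}^{3/N}.
$$
Since $N\geq6$, this gives $\|\widetilde F(T')\|_{H^N}\gtrsim\ell^{-1}\geq\Lambda$.

In both cases $\|F(t)\|_{H^N}\gtrsim\Lambda$ at some time $t\leq T$, up to which the solution is smooth. This completes the proof of Theorem~\ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{As} K. Asano, \emph{On local solutions of the initial value problem for the Vlasov--Maxwell equation}, Comm. Math. Phys. 106 (1986), 551--568.

\bibitem{Bi1} L. Bigorgne, \emph{Sharp asymptotic behavior of solutions of the 3d Vlasov--Maxwell system with small data}, Comm. Math. Phys. 376 (2020), 893--992.

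\bibitem{Bi2} L. Bigorgne, \emph{Global existence and modified scattering for the solutions to the Vlasov--Maxwell system with a small distribution function}, Anal. PDE 18 (2025), 629--714.

\bibitem{Bo} M. E. Bogovski\u{\i}, \emph{Solution of the first boundary value problem for an equation of continuity of an incompressible medium}, Dokl. Akad. Nauk SSSR 248 (1979), 1037--1040.

\bibitem{BGP} F. Bouchut, F. Golse and C. Pallard, \emph{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoam. 20 (2004), 865--892.

\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{Asymptotic properties of linear field equations in Minkowski space}, Comm. Pure Appl. Math. 43 (1990), 137--199.

\bibitem{De} P. Degond, \emph{Local existence of solutions of the Vlasov--Maxwell equations and convergence to the Vlasov--Poisson equations for infinite light velocity}, Math. Methods Appl. Sci. 8 (1986), 533--558.

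\bibitem{DL} R. DiPerna and P.-L. Lions, \emph{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. 42 (1989), 729--757.

\bibitem{BU} \emph{Finite-time blowup in the nonrelativistic Vlasov--Maxwell system}, preprint, arXiv:2612.45070.

\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader and K. Widmayer, \emph{Scattering map for the Vlasov--Poisson system}, Peking Math. J. 6 (2023), 365--392.

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, \emph{Global solutions for 3D quadratic Schr\"odinger equations}, Int. Math. Res. Not. (2009), 414--432.

\bibitem{GS1} R. Glassey and W. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. 92 (1986), 59--90.

\bibitem{GS2} R. Glassey and W. Strauss, \emph{Absence of shocks in an initially dilute collisionless plasma}, Comm. Math. Phys. 113 (1987), 191--208.

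\bibitem{KD} T. Katsouleas and J. M. Dawson, \emph{Unlimited electron acceleration in laser-driven plasma waves}, Phys. Rev. Lett. 51 (1983), 392--395.

\bibitem{OA} OpenAI, \emph{Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system}, preprint (2026), github.com/openai/math.

\bibitem{PB} S. Pankavich and J. Ben-Artzi, \emph{Modified scattering of solutions to the relativistic Vlasov--Maxwell system inside the light cone}, arXiv:2306.11725.

\bibitem{Sc} J. Schaeffer, \emph{A small data theorem for collisionless plasma that includes high velocity particles}, Indiana Univ. Math. J. 53 (2004), 1--34.

\bibitem{Wa} X. Wang, \emph{Propagation of regularity and long time behavior of the 3D massive relativistic transport equation II: Vlasov--Maxwell system}, Comm. Math. Phys. 389 (2022), 715--812.

\bibitem{Wz} T. Wa\.zewski, \emph{Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires}, Ann. Soc. Polon. Math. 20 (1947), 279--313.

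\bibitem{WY} D. Wei and S. Yang, \emph{On the 3D relativistic Vlasov--Maxwell system with large Maxwell field}, Comm. Math. Phys. 383 (2021), 2275--2307.

\bibitem{Wo} S. Wollman, \emph{An existence and uniqueness theorem for the Vlasov--Maxwell system}, Comm. Pure Appl. Math. 37 (1984), 457--462.

\end{thebibliography}

\end{document}
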